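\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\sg}{\mathsf g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ii}{\mathrm i}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ev}{^{\rm e}}
\newcommand{\od}{^{\rm o}}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

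\title{\bf KAM for reversible fully nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We construct Cantor families of small, analytic,
linearly stable quasi-periodic standing waves for autonomous, reversible,
fully nonlinear Klein--Gordon equations on the circle. No twist condition is
needed if the mass avoids a set of Hausdorff dimension zero.
\\[1.5mm]
{\sc AMS subject classification}: 37K55, 35L70.

\section{Introduction}

The difficulty of a KAM theorem for a PDE grows with the number of derivatives
in the nonlinearity. Perturbations of maximal order have been treated for
dispersive models such as KdV \cite{BBM}, the Schr\"odinger equation \cite{FP}
and water waves \cite{BBHM}. Less is known for wave equations. The semilinear
theory goes back to Kuksin \cite{K}, Wayne \cite{W} and P\"oschel \cite{P}.
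With one derivative, periodic solutions were found by Bourgain \cite{B}, and
quasi-periodic ones by Berti, Biasco and Procesi, first for a Hamiltonian model
\cite{BBP1} and then, in \cite{BBP}, for reversible nonlinearities
\begin{equation}\label{gBBP}
g=\kappa_1y^3+\kappa_2yy_x^2+\kappa_3yy_t^2+g^{(\ge5)}(x,y,y_x,y_t).
\end{equation}
The main theorem of \cite{BBP} requires a twist condition and a non-resonance
condition on the mass.

With two derivatives, the results known to us concern forced or linear
equations. Corsi and Montalto \cite{CM} treat the forced Kirchhoff equation,
whose principal part does not depend on $x$. Berti, Feola, Procesi and
Terracina \cite{BFPT} prove the reducibility of linear Klein--Gordon equations
with quasi-periodic perturbations of order two, and Chatzikaleas and Smulevici
\cite{CS} give a second approach based on null coordinates. It is pointed out
in \cite{BFPT} that no KAM theorem was available for nonlinearities with two
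derivatives.

In this paper we prove such a theorem for the autonomous equation
\begin{equation}\label{NLW}
y_{tt}-y_{xx}+my=g(x,Jy),\qquad Jy:=(y,y_x,y_t,y_{xx},y_{xt},y_{tt}),
\end{equation}
where $x\in\T:=\R/2\pi\Z$ and $m>0$. We assume reversibility in time and in
space:
\begin{equation}\label{sym}
g(x,y,y_x,-y_t,y_{xx},-y_{xt},y_{tt})=g(x,Jy)
=g(-x,y,-y_x,y_t,y_{xx},-y_{xt},y_{tt}).
\end{equation}
Neither symmetry can simply be dropped, as the examples $y_t^3$ and $y_x^3$ of
\cite[Proposition 1.1]{BBP} show.

\subsection{Main results}

Let $g$ be real analytic near $\T\times\{0\}$, satisfy \eqref{sym}, and vanish
to second order at $Jy=0$. Let $\cI\subset\N_0:=\{0,1,2,\dots\}$ be any set of
$\nu\ge1$ tangential sites. The linear equation has the solutions
$u_\xi(\bar\omega t,x)$, where
\[
u_\xi(\varphi,x):=\sum_{k\in\cI}\xi_k\cos\varphi_k\cos kx,\qquad
\bar\omega:=(\lambda_k)_{k\in\cI},\qquad \lambda_j:=\sqrt{j^2+m}.
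\]
A function on $\T^\nu\times\T$ is \emph{bi-even} if it is even in $\varphi$ and
even in $x$. Its amplitude $\fa(u)=(\fa_k(u))_{k\in\cI}$ is the vector of the
coefficients of $\cos\varphi_k\cos kx$ in its Fourier series.

\begin{theorem}\label{main}
For all $m>0$ outside a set of Hausdorff dimension zero, depending on $g$ and
$\cI$, there is a Borel set $\mathcal C\subset(0,\infty)^\nu$ with
$\rho^{-\nu}|\mathcal C\cap(0,\rho)^\nu|\to1$ as $\rho\to0$ such that, for every
$\xi\in\mathcal C$, equation \eqref{NLW} has a solution $y=u(\omega t,x)$ with
the following properties.
\begin{itemize}
\item[\rm(S1)] The function $u$ is real analytic and bi-even, $\fa(u)=\xi$, and
$\omega$ is rationally independent. As $\xi\to0$ we have $\omega\to\bar\omega$
and $u=u_\xi+o(|\xi|)$, uniformly on a fixed complex strip.
\item[\rm(S2)] On functions even in $x$, the linearized equation is conjugated
by a map $\mathcal R(\omega t)$ to a constant coefficient system
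\[
\dot\vartheta=TI,\quad \dot I=0,\quad \dot\zeta_j=\ii\mu_j\zeta_j,\qquad
\vartheta,I\in\R^\nu,\quad \mu_j\in\R,\quad j\in\N_0\setminus\cI.
\]
For each $s\in\N_0$ the $\mathcal R(\varphi)$ are isomorphisms from the even
functions in $H^{s+1}\times H^s$ onto $\R^{2\nu}\times\ell^2_s$, strongly
continuous in $\varphi$, and uniformly bounded together with their inverses. In
particular the Lyapunov exponents vanish.
\end{itemize}
\end{theorem}

Here $\ell^2_s$ is the sequence space with weights $(1+j)^s$. We call a mass
\emph{regular} if the conclusion of Theorem \ref{main} holds for it.

A weak non-degeneracy assumption makes the regular masses explicit. We say that
$m$ is \emph{non-resonant} if the numbers
\begin{equation}\label{div0}
\bar\omega\cdot\ell+k,\qquad \bar\omega\cdot\ell+\lambda_j,\qquad
\bar\omega\cdot\ell+\lambda_i\pm\lambda_j
\end{equation}
are different from zero for all $\ell\in\Z^\nu\setminus\{0\}$, $k\in\Z$ and
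$i,j\in\N_0\setminus\cI$. Every transcendental mass is non-resonant. For a
non-resonant mass, \eqref{NLW} has a unique formal solution in powers of $\xi$,
its Lindstedt series. This series determines a formal frequency $\omega(\xi)$
and a formal mean speed $c(\xi)$ of the characteristics, see section
\ref{sec:twist}. If $g$ contains no second derivatives then $c=1$. We say that
$m$ is \emph{twisting} if the $\nu$ components of the formal series
$\omega(\xi)/c(\xi)-\bar\omega$ are linearly independent.

\begin{theorem}\label{twist}
Every non-resonant twisting mass is regular. If one such mass exists, then all
but countably many masses are regular.
\end{theorem}

For the class considered in \cite{BBP}, no mass has to be excluded.

\begin{theorem}\label{allm}
Let $g$ have the form \eqref{gBBP} and let $0\notin\cI$. The conclusion of
{\rm\cite[Theorem 1.1]{BBP}} holds for every $m>0$ satisfying the twist condition
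$\kappa_1+(\kappa_2+\kappa_3)k^2+\kappa_3m\ne0$, $k\in\cI$. The non-resonance
condition on the mass assumed there is unnecessary.
\end{theorem}

We add some comments on these statements.

\begin{enumerate}
\item {\bf Order of the nonlinearity.} It was suggested in \cite{BBP}, on the
basis of the blow-up results of Klainerman and Majda \cite{KM}, that one
derivative might be the maximum allowed. Theorem \ref{main} shows that this is
not so when $m>0$.

\item {\bf Leading term.} Theorem \ref{main} assumes nothing on the Taylor
expansion of $g$ beyond \eqref{sym}. The leading term may be quadratic, may
depend on $x$, and may produce no twist. The site $0$ is allowed.

\item {\bf Twist.} If the leading term $g_3$ of $g$ is cubic, the quadratic part
of $\omega_k/c$ is
\begin{equation}\label{twistf}
-\frac{\fa_k(g_3)}{2\lambda_k\xi_k}
-\frac{\lambda_k}{2}\av\big(\partial_{y_{xx}}g_3+\partial_{y_{tt}}g_3\big),
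\end{equation}
where $g_3$ and its derivatives are evaluated on the linear wave and $\av$ is
the mean value. Take for example the nonlinear string of \cite{KM} with a mass
term,
\[
y_{tt}-(1+y_x^2)\,y_{xx}+my=0 .
\]
If $0\notin\cI$, \eqref{twistf} equals
$-\frac1{8\lambda_k}\big(\frac14k^4\xi_k^2+m\sum_{h\in\cI}h^2\xi_h^2\big)$. The
matrix $(\frac14k^2\delta_{kh}+m)_{k,h}$ is positive definite, so every
transcendental mass is regular.

\item {\bf What remains open.} We do not know whether the non-regular masses
are countable for \emph{every} $g$. By Theorem \ref{twist} this can fail only
if the Lindstedt series is degenerate to all orders at all non-resonant masses.
Outside the class \eqref{gBBP}, Theorem \ref{twist} says nothing about resonant
masses.
\end{enumerate}

The next {\it non-existence} result shows that Theorem \ref{main} is false with
``all $m>0$'', and that ``countably many'' cannot be replaced by ``finitely
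many'' in Theorem \ref{twist}.

\begin{proposition}
Let $g=\sum_{j\ge1}e^{-j}\cos(jx)\,y^2$ and $\cI=\{0\}$. None of the masses
$m=j^2/3$, $j\ge1$, is regular, while all but countably many masses are.
\end{proposition}

\begin{proof}
Let $m=j^2/3$ and suppose that (S1) holds along a sequence $\xi\to0$. Then
$u^2=\frac12\xi^2(1+\cos2\varphi)+o(\xi^2)$. The coefficient of $\cos\varphi$ in
the equation gives $m-\omega^2=o(\xi)$. The coefficient of $\cos2\varphi\cos jx$
gives $4(m-\omega^2)\,o(\xi)=\frac12e^{-j}\xi^2+o(\xi^2)$, a contradiction. For
a non-resonant mass, the quadratic part of $\omega(\xi)$ is
$-\frac{\xi^2}{4\sqrt m}\sum_{j\ge1}e^{-2j}
\big(\frac1{j^2+m}+\frac1{2(j^2-3m)}\big)$. It is not zero for $m<1/3$, so
Theorem \ref{twist} applies.
\end{proof}

\subsection{About the proof of Theorem \ref{main}}

\noindent{\bf Null coordinates.} A change of variables mixing time and space
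gives the linearized operator a constant principal part. This use of null
coordinates in the quasi-periodic setting is due to \cite{CS}. As in
\cite{BFPT,CS}, a second transport equation removes the first order terms. We
do this by multiplying $H_\tau-H_\sigma$ by an exponential, where $H$ is the
unknown and $(\tau,\sigma)$ are the new coordinates. What remains is an operator
of order $-1$, plus a bounded operator that couples only frequencies of opposite
sign. Neither pseudo-differential calculus nor the quasi-T\"oplitz structure of
\cite{BBP} is needed.

\smallskip\noindent{\bf A single Newton scheme.} The solution, the null
coordinates, the exponential factor and the reducing matrix are all unknowns of
one quadratic iteration. Analyticity is measured in the current null
coordinates, so the losses of domain are summable. No linear reducibility
theorem is used as an input.

\smallskip\noindent{\bf Tangential directions.} The frequency is a counterterm,
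as in Moser \cite{Mo}. The linearized equation has the approximate solutions
$\partial_{\varphi_k}u$, a fact exploited in the Hamiltonian case in \cite{BB}.
Together with reversibility, it forces the tangential block of the normal form
to be nilpotent up to the current error.

\smallskip\noindent{\bf Small divisors.} Transversality comes from the mass, as
in the degenerate KAM theory of \cite{Ru,BaBM}. We work in a strip of width
proportional to $|\log\e|$, where $\e$ is the size of the solution. The Fourier
cut-offs are then independent of $\e$, and the divisors at each step may be as
small as a fixed power of the error. This gives both the dimension bound and
Theorem \ref{twist}.

\section{Matrix formalism}

We write $\jb k:=1+|k|$ and $|\ell|:=\sum_h|\ell_h|$. For a function
$H(\theta,\sigma)$ on $\T^\nu\times\T$ we set
\[
\check H(\theta,\sigma):=H(\theta,-\sigma),\qquad
H\ev:=\tfrac12(H+\check H),\qquad H\od:=\tfrac12(H-\check H).
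\]
We call $H$ \emph{jointly even} or \emph{jointly odd} if
$H(-\theta,-\sigma)=\pm H(\theta,\sigma)$. Partial means are denoted by
$\av_\theta$, $\av_\sigma$, and $\partial_\sigma^{-1}$ is the primitive with zero
mean. The same notation is used in the variables $(\varphi,x)$.

Fix $a>0$ and a small $\gamma_0>0$, and put
\[
L:=\tfrac12|\log\gamma_0|,\qquad
\T_r:=\big\{(\theta,\sigma):\ \max_h|\mathrm{Im}\,\theta_h|<rL,\
|\mathrm{Im}\,\sigma|<ra\big\},\qquad |H|_r:=\sup_{\T_r}|H| .
\]
The mass is allowed to lie in a small complex neighbourhood of a compact
interval of $(0,\infty)$.

\subsection{Norms}

A \emph{vector} is a sequence $z=(z_j(\theta))_{j\in\N_0}$ with
$z_j(\theta)\in\C^2$. A \emph{matrix} $R=(R_{ij}(\theta))_{i,j\in\N_0}$ has
$2\times2$ blocks. We use the $\ell^1$ norm on $\C^2$ and the induced norm on
blocks. In terms of Fourier coefficients in $\theta$ we define
\begin{align*}
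\|z\|_r&:=\sum_{\ell,j}e^{r(L|\ell|+aj)}|z_j(\ell)|,\\
\|R\|_{0,r}&:=\sum_{\ell\in\Z^\nu,\,k\in\Z}e^{r(L|\ell|+a|k|)}
\sup_{i-j=k}\jb k\,|R_{ij}(\ell)|,\\
\|R\|_{1,r}&:=\sum_{\ell\in\Z^\nu,\,k\in\Z}e^{r(L|\ell|+a|k|)}
\sup_{i-j=k}\max\{\jb i,\jb j\}\,|R_{ij}(\ell)|,\\
\|R\|_{*,r}&:=\|R^{\rm d}\|_{1,r}+\|R^{\rm a}\|_{0,r}.
\end{align*}
Here $R^{\rm d}$ and $R^{\rm a}$ retain the diagonal and the antidiagonal
entries of each block. We often omit $r$.

\begin{lemma}\label{alg} {\bf (Products)}
We have $\|R\|_0\le\|R\|_1$, $\|R\|_0\le\|R\|_*\le2\|R\|_1$, and
\[
\|Rz\|\le\|R\|_0\|z\|,\qquad \|RF\|_0\le\|R\|_0\|F\|_0,\qquad
\|RF\|_1,\ \|FR\|_1\le\|R\|_0\|F\|_1 .
\]
Hence multiplication by $\mathrm{Id}+F$, on either side, increases $\|\cdot\|_*$
at most by the factor $1+2\|F\|_1$.
\end{lemma}

\begin{proof}
Use $\jb{i-j}\le\max\{\jb i,\jb j\}\le\jb{i-h}\max\{\jb h,\jb j\}$ and
$\jb{i-j}\le\jb{i-h}\jb{h-j}$.
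\end{proof}

We denote by $\Pi_K$ the truncation to the modes $|\ell|\le K$ in $\theta$. In
each of these norms, $\mathrm{Id}-\Pi_K$ gains a factor $e^{-K\delta L}$ when $r$
is lowered by $\delta$.

\subsection{Coordinates}

Our first order systems act on pairs $(w,\eta)$, where $w=w(\theta,\sigma)$ and
$\eta=\eta(\theta)$. We identify a pair with the vector $z$ given by
\begin{equation}\label{z}
z_j^\pm:=\text{coefficient of $\cos j\sigma$ in }\
w\ev\mp\ii\lambda_j\big(\eta-\partial_\sigma^{-1}w\od\big).
\end{equation}
If $w=\sum w_je^{\ii j\sigma}$, then $z_0^\pm=w_0\mp\ii\lambda_0\eta$ and
$z_j^\pm=w_j+w_{-j}\pm\frac{\lambda_j}j(w_j-w_{-j})$ for $j\ge1$. Given
$\varpi\in\C^\nu$ we set
\[
D:=\varpi\cdot\partial_\theta,\qquad X:=D+\partial_\sigma,\qquad
\check X:=D-\partial_\sigma .
\]
Substitution in \eqref{z} shows that the operator
\begin{equation}\label{D0}
\cD_0(w,\eta):=\big(Xw+m(\eta-\partial_\sigma^{-1}w\od),\ D\eta-\av_\sigma w\big)
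\end{equation}
acts on $z_j^\pm$ as $D\pm\ii\lambda_j$.

\begin{lemma}\label{mult}
Let $1\le r<r+\delta\le3$. The maps sending $(w,\eta)$ to $(Hw,0)$ and to
$(H\check w,0)$ are bounded by $C\delta^{-C}|H|_{r+\delta}$, in the norms
$\|\cdot\|_{0,r}$ and $\|\cdot\|_{*,r}$ respectively. The maps sending $(w,\eta)$
to $(\partial_\sigma^{-1}w\od,0)$, $(\eta,0)$ and $(0,\av_\sigma w)$ are bounded
in the norm $\|\cdot\|_{1,r}$.
\end{lemma}

\begin{proof}
The passage from the blocks $(w_0,\eta)$ and $(2w_j,2w_{-j})$, $j\ge1$, to $z$
has the form $\mathrm{Id}+F$ with $\|F\|_1\le C$, and so has its inverse. By
Lemma \ref{alg} we may use these blocks. The first two maps have entries
$H_{i-j}$ and $H_{i+j}$, $i,j\in\Z$, and $|i\pm j|\ge\big||i|-|j|\big|$. The
diagonal entries of the blocks of the second map have $ij\ge0$, so they decay
exponentially in $|i|+|j|$. This absorbs the weight in $\|\cdot\|_1$. The last
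three maps are block diagonal with blocks of size $O(\jb j^{-1})$.
\end{proof}

We introduce rotating coordinates $\zeta$ on the tangential sites by
$z=\Phi_0\zeta$, where
\begin{equation}\label{Phi0}
z_j^\pm=\zeta_j^\pm\quad(j\notin\cI),\qquad
z_j^\pm=-\lambda_je^{\mp\ii\theta_j}(\vartheta_j\pm\ii I_j),\quad
\zeta_j=(\vartheta_j,I_j)\quad(j\in\cI).
\end{equation}
Then $\|\Phi_0^{\pm1}-\mathrm{Id}\|_{1,2}\le C\gamma_0^{-1}$. We write
$\zeta^\vartheta$ and $\zeta^I$ for the tangential components of a vector $\zeta$.

\subsection{Reversible matrices and normal forms}

Consider the involution
$\cS(w,\eta):=(-w(-\theta,-\sigma),\eta(-\theta))$. It sends $z^\pm_j(\theta)$ to
$-z_j^\mp(-\theta)$. In the coordinates $\zeta$ it acts in the same way for
$j\notin\cI$, and sends $(\vartheta,I)(\theta)$ to $(-\vartheta,I)(-\theta)$. A
matrix is \emph{reversible} if it anticommutes with $\cS$.

\begin{definition} {\bf (Normal form)}
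A normal form is a constant matrix $N$ acting as
\[
(N\zeta)^\vartheta=T_1\zeta^I,\qquad (N\zeta)^I=T_2\zeta^\vartheta,\qquad
(N\zeta)_j^\pm=\pm\ii\Omega_j\zeta_j^\pm\quad(j\notin\cI),
\]
where $T_1,T_2$ are $\nu\times\nu$ matrices. We denote by $N^\circ$ the normal
form obtained by setting $T_2=0$, and by $N_0$ the one with $T_1=T_2=0$ and
$\Omega_j=\lambda_j$.
\end{definition}

For a matrix $R$, let $[R]$ be the part of $\av_\theta R$ made of the blocks with
$i,j\in\cI$ and of the diagonal entries of the blocks with $i=j\notin\cI$. If $R$
is reversible, then $[R]$ is a normal form. Moreover
$\|[R]\|_1\le C\|R\|_*$. If $\varpi=\bar\omega$, then
$\Phi_0^{-1}\cD_0\Phi_0=D+N_0$.

\section{The linearized operator}\label{sec:lin}

Let $\sg$ be a small holomorphic nonlinearity satisfying \eqref{sym}. With
$\partial_\omega:=\omega\cdot\partial_\varphi$ in place of $\partial_t$, we set
\[
\cF(u,\omega):=\partial_\omega^2u-u_{xx}+mu-\sg(x,Ju).
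\]
If $u$ is bi-even, so is $\cF(u,\omega)$, and $\cL:=\partial_u\cF(u,\omega)$
commutes with the reflections in $\varphi$ and in $x$. Its principal part is
\[
A_2\partial_\omega^2+A_1\partial_\omega\partial_x-A_0\partial_x^2,\qquad
A_2=1-\partial_{y_{tt}}\sg,\quad A_1=-\partial_{y_{xt}}\sg,\quad
A_0=1+\partial_{y_{xx}}\sg .
\]
The functions $A_0,A_2$ are bi-even, and $A_1$ is odd in $\varphi$ and in $x$. Let
$b$ be the root close to $1$ of $A_2b^2-A_1b-A_0=0$. Then $b$ is jointly even and
the other root is $-\check b$. So $\cL$ has the same principal part as
$A_2Y\check Y$, where
\[
Y:=\partial_\omega+b\,\partial_x,\qquad
\check Y:=\partial_\omega-\check b\,\partial_x .
\]

\subsection{Null coordinates}

Given $c$ close to $1$ and a small jointly odd function $\chi$, we define
\begin{equation}\label{G}
\varpi:=\omega/c,\qquad
G(\varphi,x):=(\varphi-\varpi\chi\ev,\ x+\chi\od),\qquad \Psi:=G^{-1},
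\end{equation}
\[
E_2:=Y\chi+b-c,\qquad \varrho:=c-Y\chi\ev .
\]
The map $G$ commutes with both reflections, and $E_2$, $\varrho$ are jointly even.
Since $b+Y\chi\od=\varrho+E_2$, the chain rule gives
\begin{equation}\label{Ychain}
Y(H\circ G)=\varrho\,(XH)\circ G+E_2\,(\partial_\sigma H)\circ G .
\end{equation}
Reflecting in $x$ gives the same formula with $\check Y$, $\check\varrho$,
$\check X$ and $-\check E_2$.

\begin{lemma}\label{null}
Let $q:=(A_2\varrho\check\varrho)\circ\Psi$. There are a jointly odd function $p$
and a bi-even function $V$ such that
\[
\big(\cL(H\circ G)\big)\circ\Psi=q\,\cM H+\mathcal EH,\qquad
\cM:=X\check X+p\check X+\check pX+V .
\]
Here $\mathcal E$ is a combination of $D\partial_\sigma$ and $\partial_\sigma^2$
with coefficients bounded by $C(|E_2|+|\check E_2|)\circ\Psi$. The functions $q$,
$p$, $V$ are the compositions with $\Psi$ of holomorphic functions of
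$x,m,\omega,c$ and of the derivatives of order at most two of $u$, $\chi\ev$,
$\chi\od$.
\end{lemma}

\begin{proof}
By \eqref{G}, $\partial_\omega$ and $\partial_x$ are transformed into
combinations of $D$ and $\partial_\sigma$, with coefficients depending on first
derivatives of $\chi$. So $\cL$ becomes a second order operator in $D$ and
$\partial_\sigma$. By \eqref{Ychain} its principal part is that of
$A_2(\varrho X+E_2\partial_\sigma)(\check\varrho\check X-\check E_2\partial_\sigma)$,
with coefficients composed with $\Psi$. This gives $q$ and $\mathcal E$. The lower
order terms have the stated form because the transformed operator commutes with
both reflections.
\end{proof}

\subsection{The first order system}

Given a jointly even function $f$, we set $E_3:=Xf+p$ and
\begin{align*}
\mathcal H(w,\eta)&:=\eta-\partial_\sigma^{-1}(e^fw)\od,\\
\cD(w,\eta)&:=\big(Xw+\check p\,e^{\check f-f}\check w+Ve^{-f}\mathcal H(w,\eta),\
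D\eta-\av_\sigma(e^fw)\big),\\
\mathcal KH&:=(e^{-f}\check XH,\ \av_\sigma H),\qquad
\mathcal JU:=(e^{-f}U,0).
\end{align*}
The function $\mathcal H(w,\eta)$ is even in $\sigma$, and it is bi-even if
$\cS(w,\eta)=(w,\eta)$. By the parities of $p,V,f$, we have $\cD\cS=-\cS\cD$, and
$\cS\mathcal JU=-\mathcal JU$ for bi-even $U$.

The matrix $Q:=\cD-\cD_0$ depends only on $(p,V,f)$ and vanishes at $(0,m,0)$. By
Lemmas \ref{alg} and \ref{mult}, two such matrices with bounded data satisfy
\begin{equation}\label{Q}
\|Q-\tilde Q\|_{*,r}\le C\delta^{-C}
\big(|p-\tilde p|_{r+\delta}+|V-\tilde V|_{r+\delta}+|f-\tilde f|_{r+\delta}\big).
\end{equation}

\begin{lemma}\label{equiv} {\bf (Equivalence of $\cM$ and $\cD$)}
\begin{itemize}
\item[\rm(i)] If $H$ is even in $\sigma$, then $\mathcal H\mathcal KH=H$ and
$\cD\mathcal KH=\mathcal J(\cM H-E_3\check XH)$.
\item[\rm(ii)] Let $U$ be even in $\sigma$ and
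$\cD(w,\eta)=\mathcal JU+(d_1,d_2)$. Put $H:=\mathcal H(w,\eta)$,
$d_3:=e^f(d_1+E_3w)$ and $d_4:=d_2-\partial_\sigma^{-1}d_3\od$. Then
\[
\check XH=e^fw+d_4,\qquad \cM H=U+d_3+(X+p+\check p)\,d_4 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $v:=\check XH$ we have $\check v=XH$ and $v\od=-\partial_\sigma H$. Hence
$\mathcal H\mathcal KH=H$ and $\cM H=Xv+pv+\check p\check v+VH$. It remains to use
$X(e^{-f}v)=e^{-f}(Xv+pv-E_3v)$ and $D\av_\sigma H=\av_\sigma v$.

(ii) The function $v:=e^fw$ satisfies $Xv+pv+\check p\check v+VH=U+d_3$. The odd
part of this equation is $Dv\od+\partial_\sigma v\ev=d_3\od$. Since
$\partial_\sigma H=-v\od$, we get
\[
\check XH-v=D\eta-\partial_\sigma^{-1}Dv\od-v\ev
=D\eta-\av_\sigma v-\partial_\sigma^{-1}d_3\od=d_4 .
\]
As $d_4$ is even in $\sigma$, we also have $XH=\check v+d_4$, and the formula for
$\cM H$ follows.
\end{proof}

\section{An abstract KAM theorem}

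Fix $\cQ:=[\xi_*,1]^\nu$ with $0<\xi_*<1$, and $\cP:=[m_1,m_2]\times\cQ$ with
$m_1>0$. The parameters $(m,\xi)$ range over a small complex neighbourhood
$\mathcal U_0$ of $\cP$. For a large integer $M$ we set
\[
\gamma_n:=\gamma_0^{(3/2)^n},\qquad r_n:=1+2^{-n},\qquad K_n:=200M\,3^n .
\]
We make the following assumption.
\begin{description}
\item[(A)] The nonlinearity $\sg$ is holomorphic for $|\mathrm{Im}\,x|<3a$,
$|J|<\gamma_0^{-2}$. It satisfies \eqref{sym} and $|\sg|\le\gamma_0^{2M}$.
\end{description}

\begin{definition} {\bf (Approximate solution)}
An approximate solution on $\T_r$ is a list $\Sigma=(u,\omega,\chi,c,f,\Phi,N)$
with these properties. The map $\Psi$ in \eqref{G} is holomorphic on $\T_r$ and
$C^1$-close to the identity. The bi-even function $u$ and the jointly odd
function $\chi$ are holomorphic on $\Psi(\T_r)$, and the jointly even function
$f$ is holomorphic on $\T_r$. The invertible matrix $\Phi$ takes the coordinates
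$\zeta$ to the coordinates $z$ and commutes with $\cS$, and $N$ is a normal form.

The errors of $\Sigma$ are
\[
E_1:=\cF(u,\omega),\quad E_2=Y\chi+b-c,\quad E_3=Xf+p,\quad
R:=\Phi^{-1}\cD\Phi-D-N,
\]
and $\mathrm{err}(\Sigma):=|E_1\circ\Psi|_r+|E_2\circ\Psi|_r+|E_3|_r+\|R\|_{*,r}$.
\end{definition}

If $\tilde\Sigma$ is defined on larger domains, $\mathrm{dist}(\Sigma,\tilde\Sigma)$
denotes the sum of the norms of the differences of the components. We use the
modulus for $\omega,c$, the norm of $C^2(\Psi(\T_r))$ for $u,\chi$, that of
$C^1(\T_r)$ for $\Psi,f$, and $\|\cdot\|_{1,r}$ for $\Phi,N$.

The \emph{divisors} of $\Sigma$ of order at most $K$ are the numbers
\begin{equation}\label{div}
\varpi\cdot\ell+k,\qquad \varpi\cdot\ell+\Omega_j,\qquad
\varpi\cdot\ell+\Omega_i\pm\Omega_j,
\end{equation}
with $|\ell|\le K$, $k\in\Z$ and $i,j\in\N_0\setminus\cI$. We omit the trivial ones,
namely $(\ell,k)=0$, and $\ell=0$, $i=j$ with the minus sign. The starting point is
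$\Sigma_0:=(u_\xi,\bar\omega,0,1,0,\Phi_0,N_0)$.

\begin{theorem}\label{KAM} {\bf (KAM theorem)}
There is an absolute constant $M_0$ with the following property. Let $M\ge M_0$,
let $\gamma_0$ be small enough depending on $M,a,\cI,\cP$, and assume {\rm(A)}.
There is an algorithm which starts from $\Sigma_0$ and produces an approximate
solution $\Sigma_{n+1}$ on $\T_{r_{n+1}}$ whenever all divisors of $\Sigma_n$ of
order at most $K_n$ have modulus at least $\gamma_n$. Moreover:
\begin{itemize}
\item[\rm(i)] {\bf (Estimates)} $\mathrm{err}(\Sigma_n)\le\gamma_n^M$,
$\ \mathrm{dist}(\Sigma_{n+1},\Sigma_n)\le\gamma_n^{2M/3}$, and
$\mathrm{dist}(\Sigma_n,\Sigma_0)\le\gamma_0^{M/2}$.
\item[\rm(ii)] {\bf (Dependence on the data)} The formulas of the algorithm do not
involve $\gamma_0$. On any open set where it is defined, $\Sigma_n$ is holomorphic
in $(m,\xi)$ and in any parameter on which $\sg$ depends holomorphically. If
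$\sg=0$ then $\Sigma_n=\Sigma_0$. Replacing $\xi$, $\sg(x,J)$ by $t\xi$,
$t\sg(x,J/t)$ multiplies $u_n$ by $t$ and leaves the other components unchanged.
If $m,\xi,\sg$ are real, so are $u_n,\omega_n,\chi_n,c_n,f_n$ and the
$\Omega_{n,j}$.
\item[\rm(iii)] {\bf (Limit)} If the data are real and the algorithm never stops,
then $(u_n,\omega_n)$ converges on $\T_{3/4}$ to a solution of $\cF(u,\omega)=0$.
The vector $\omega$ is rationally independent and {\rm(S2)} holds.
\end{itemize}
\end{theorem}

For real $\sg$, let $\cP_0:=\cP$. Let $\cP_{n+1}$ be the set of points of $\cP_n$
where all divisors of $\Sigma_n$ of order at most $K_n$ have modulus at least
$2\gamma_n$, and let $\cP_\infty:=\bigcap_n\cP_n$.

\begin{theorem}\label{meas} {\bf (Measure estimate)}
Suppose in addition that $M\ge3k_0+3$ for some integer $k_0\ge1$.
\begin{itemize}
\item[\rm(i)] The sets $\cP_n$ are compact. The functions $\varpi_n$,
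$\jb j(\Omega_{n,j}-\lambda_j)$ and $\fa(u_n)$ extend from $\cP_n$ to smooth real
functions on $\cP$, whose increments from $n$ to $n+1$ have $C^{k_0}$ norm at most
$\gamma_n$.
\item[\rm(ii)] Let $\mu$ be a Borel measure on $\cP$ and $0<\alpha\le1$. Suppose
that every extended divisor $\phi$ of $\Sigma_n$ with $\ell\ne0$ satisfies
$\mu\{|\phi|\le t\}\le Bt^\alpha$ for all $t\le1$. Then, for $\gamma_0$ small
depending also on $\alpha$,
\[
\mu(\cP_n\setminus\cP_{n+1})\le CBK_n^{\nu+2}\gamma_n^{\alpha^2/2}.
\]
\end{itemize}
\end{theorem}

\section{Homological equations}

In this section and the next, $\gamma:=\gamma_n$, $K:=K_n$, $r:=r_n$ and
$\delta:=2^{-n}/100$. We write $A\lessdot B$ if $A\le\gamma^{-C}B$ for an
\emph{absolute} constant $C$, once $\gamma_0$ is small enough, uniformly in $n$.
Since $\gamma_n$ decays super-exponentially, every fixed constant and every fixed
power of $K$ or $\delta^{-1}$ is $\lessdot1$. So is $\gamma_0^{-1}$. Note that
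\begin{equation}\label{trunc}
e^{-K\delta L}=\gamma^M .
\end{equation}

\begin{lemma}\label{homo} {\bf (Solution of the homological equations)}
Assume that $|\varpi-\bar\omega|$, $|T_1|$ and all $\jb j|\Omega_j-\lambda_j|$ are
at most $1$, and that the divisors of order at most $K$ have modulus at least
$\gamma$. Each of the following equations has a unique solution which is fixed by
$\Pi_K$ and normalized as indicated.
\begin{itemize}
\item[\rm(i)] The equation $XH=\Pi_KU$, where $\av U=0$, with $\av H=0$. We have
$|H|_{r-\delta}\lessdot|U|_r$. If $U$ is jointly even then $H$ is jointly odd, and
conversely.
\item[\rm(ii)] The equation $(D+N^\circ)\zeta=\Pi_K\mathsf v$, where
$\cS\mathsf v=-\mathsf v$ and $\av_\theta\mathsf v^\vartheta=0$, with
$\av_\theta\zeta^\vartheta=\av_\theta\zeta^I=0$. We have $\cS\zeta=\zeta$ and
$\|\zeta\|_r\lessdot\|\mathsf v\|_r$.
\item[\rm(iii)] The equation $(DF)+N^\circ F-FN^\circ+\Pi_KR=[R]$, where $R$ is
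reversible, with $[F]=0$. The matrix $F$ commutes with $\cS$, and
$\|F\|_{1,r}\lessdot\|R\|_{*,r}$.
\end{itemize}
The same holds with $r$ replaced by any smaller number not less than $1$.
\end{lemma}

\begin{proof}
For (i), divide the Fourier coefficients by $\ii(\varpi\cdot\ell+k)$. In (ii),
$\mathsf v^I$ is odd and so has zero mean. We solve first for $\zeta^I$, then for
$\zeta^\vartheta$, dividing by $\ii\varpi\cdot\ell$. The other components are
divided by $\ii(\varpi\cdot\ell\pm\Omega_j)$.

For (iii), fix $\ell$ and group together all tangential rows, and all tangential
columns. On each group of entries not contained in $[\,\cdot\,]$, the operator on
$F$ is, up to a factor $\pm\ii$, a divisor plus a bounded nilpotent map. This map
comes from $T_1$ and its cube is zero. So the inverse is bounded by $C\gamma^{-3}$.
This suffices for the diagonal entries of the blocks. It also suffices when $i$ or
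$j$ is in $\cI$, because then $\max\{\jb i,\jb j\}\le C\jb{i-j}$. For the remaining
antidiagonal entries, the divisor is $\pm\varpi\cdot\ell+\Omega_i+\Omega_j$. Its
modulus is at least
\[
\max\{\gamma,\ i+j-CK\}\ge\gamma\max\{\jb i,\jb j\}/(C'K),
\]
which supplies the missing weight. All symmetries follow from uniqueness.
\end{proof}

\section{Proof of Theorems \ref{KAM} and \ref{meas}}

\subsection{First step}

On $\T_{5/2}$ we have $|Ju_\xi|\le C\gamma_0^{-5/4}$. By (A) and Cauchy estimates,
for $\Sigma_0$ the functions $E_1$, $E_2=b-1$, $E_3=p$ and $V-m$ are
$O(\gamma_0^{2M})$ there. Since $R=\Phi_0^{-1}Q\Phi_0$, \eqref{Q} gives
$\mathrm{err}(\Sigma_0)\lessdot\gamma_0^{2M}$. Hence
$\mathrm{err}(\Sigma_0)\le\gamma_0^M$ for $M$ large.

\subsection{The KAM step}

\noindent{\bf Iterative hypotheses.} Let $\Sigma=\Sigma_n$ satisfy
$\mathrm{err}(\Sigma)\le\gamma^M$, $\mathrm{dist}(\Sigma,\Sigma_0)\le\gamma_0^{M/2}$
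and the condition on the divisors. Then $Ju$ stays in half of the ball in (A), the
functions $b-1$, $\varrho-1$, $q-1$, $p$, $V-m$ are $O(\gamma_0^{M/2})$, and
$\Psi(\T_r)\supset\T_{3/4}$. By a Neumann series,
$\|\Phi^{\pm1}-\mathrm{Id}\|_1\lessdot1$.

We denote by $\cO_k$ any quantity which is $\lessdot\gamma^{kM}$. Functions of
$(\theta,\sigma)$ are measured in the sup norm, and so are functions of
$(\varphi,x)$ after composition with $\Psi$. Since $d\Psi$ is close to the
identity, Cauchy estimates apply to both. Each Cauchy estimate, truncation,
composition, or passage between functions and vectors lowers $r$ by $\delta$. This
happens fewer than fifty times in succession, so the final estimates hold on
$\T_{r_{n+1}}$. By \eqref{trunc}, $\mathrm{Id}-\Pi_K$ turns $\cO_1$ into $\cO_2$.

\smallskip\noindent{\bf The tangential block.} For $k\in\cI$ we define
\[
H_k:=(\partial_{\varphi_k}u)\circ\Psi,\qquad W_k:=\Phi^{-1}\mathcal KH_k,\qquad
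Z_k:=\Phi^{-1}\mathcal J\big(q^{-1}(\partial_{\omega_k}\cF)\circ\Psi\big).
\]
These are all $\cO_0$. Let $W$ and $Z$ have columns $W_k$ and $Z_k$.

\begin{lemma}\label{tang}
The $\nu\times\nu$ matrices $\av_\theta W^\vartheta$ and $\av_\theta Z^\vartheta$
have bounded inverses, and $T_2=\cO_1$.
\end{lemma}

\begin{proof}
First let $\sg=0$ and $\Sigma=\Sigma_0$. Then $\mathcal KH_k$ has only the
components $z_k^\pm=-\lambda_k\xi_ke^{\mp\ii\theta_k}$, so that $\vartheta_k=\xi_k$
by \eqref{Phi0}. Also
$\partial_{\omega_k}\cF=-2\lambda_k\xi_k\cos\varphi_k\cos kx$, which gives
$\vartheta_k=2\xi_k\cos^2\theta_k$. Hence both matrices equal $\mathrm{diag}(\xi)$.
In general we estimate them on $\T_{1/2}$, with a fixed loss of domain. They differ
from $\mathrm{diag}(\xi)$ by $O(\gamma_0^{M/2-C})$ with $C$ absolute, and the first
claim follows.

The equation is autonomous, so
$\cL\,\partial_{\varphi_k}u=\partial_{\varphi_k}E_1=\cO_1$. Lemma \ref{null} gives
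$\cM H_k=\cO_1$, and Lemma \ref{equiv}(i) gives $\cD\mathcal KH_k=\cO_1$. Therefore
\[
(D+N)W_k=\Phi^{-1}\cD\mathcal KH_k-RW_k=\cO_1 .
\]
Averaging the $I$-components, we get $T_2\av_\theta W^\vartheta=\cO_1$.
\end{proof}

\noindent{\bf The new solution.} For $\hat\omega\in\C^\nu$ let
\[
U:=-q^{-1}\Big(E_1+\sum_k\hat\omega_k\,\partial_{\omega_k}\cF\Big)\circ\Psi,\qquad
\mathsf v:=\Phi^{-1}\mathcal JU .
\]
The function $U$ is bi-even, so $\cS\mathsf v=-\mathsf v$. By Lemma \ref{tang} there
is a unique $\hat\omega$ such that $\av_\theta\mathsf v^\vartheta=0$, and
$\hat\omega,\mathsf v=\cO_1$. Let $\zeta=\cO_1$ be given by Lemma \ref{homo}(ii).
Since $N-N^\circ$ and $R$ are $\cO_1$,
\[
\cD\Phi\zeta=\Phi\big(\Pi_K\mathsf v+(N-N^\circ+R)\zeta\big)=\mathcal JU+\cO_2 .
\]
The function $H:=\mathcal H\Phi\zeta$ is bi-even and $\cO_1$. Lemma \ref{equiv}(ii)
gives $\cM H=U+\cO_2$. By Lemma \ref{null}, $h:=H\circ G$ satisfies
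\[
E_1+\cL h+\sum_k\hat\omega_k\,\partial_{\omega_k}\cF=\cO_2 .
\]
We set $u_+:=u+h$ and $\omega_+:=\omega+\hat\omega$. By Taylor's formula,
$E_{1,+}=\cO_2$.

\smallskip\noindent{\bf The new null coordinates.} Let $b_+$ and $Y_+$ correspond
to $(u_+,\omega_+)$. The coefficients of $Y_+-Y$ are $\cO_1$, and so is the jointly
even function $\tilde E_2:=Y_+\chi+b_+-c$. Choose $\hat c=\cO_1$ so that
$U_2:=\big((\hat c-\tilde E_2)/\varrho\big)\circ\Psi$ has zero mean. Solve
$XH^{(2)}=\Pi_KU_2$ by Lemma \ref{homo}(i), and set
\[
\hat\chi:=H^{(2)}\circ G=\cO_1,\qquad \chi_+:=\chi+\hat\chi,\qquad c_+:=c+\hat c .
\]
By \eqref{Ychain}, $Y\hat\chi=\hat c-\tilde E_2+\cO_2$. Hence
\[
E_{2,+}=\tilde E_2+Y\hat\chi-\hat c+(Y_+-Y)\hat\chi=\cO_2 .
\]
Moreover $\hat\varpi:=\varpi_+-\varpi=\cO_1$ and $G_+\circ\Psi=\mathrm{id}+\cO_1$. By
the contraction principle, $G_+\circ\Psi$ has an inverse $\psi=\mathrm{id}+\cO_1$ on
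a smaller strip. We put $\Psi_+:=\Psi\circ\psi$, so that $\Psi_+-\Psi=\cO_1$. All
previous bounds hold on $\Psi_+$ of the smaller strip, which is contained in the old
domain. By the last statement of Lemma \ref{null} and the mean value theorem,
$p_+-p$ and $V_+-V$ are $\cO_1$.

\smallskip\noindent{\bf The new exponential factor.} Let
$X_+:=X+\hat\varpi\cdot\partial_\theta$. The function $\tilde E_3:=X_+f+p_+$ is
$\cO_1$. It is jointly odd and so has zero mean. Solve $X\hat f=-\Pi_K\tilde E_3$ and
set $f_+:=f+\hat f$. Then $\hat f=\cO_1$ and
\[
E_{3,+}=(\mathrm{Id}-\Pi_K)\tilde E_3+\hat\varpi\cdot\partial_\theta\hat f=\cO_2 .
\]

\noindent{\bf The new normal form.} Let $D_+:=\varpi_+\cdot\partial_\theta$. We have
$\cD_+-\cD=\hat\varpi\cdot\partial_\theta+Q_+-Q$. Therefore
$\Phi^{-1}\cD_+\Phi=D_++N^\circ+\tilde R$, where
\[
\tilde R:=R+(N-N^\circ)+\Phi^{-1}(\hat\varpi\cdot\partial_\theta\Phi)
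+\Phi^{-1}(Q_+-Q)\Phi .
\]
This matrix is reversible. By \eqref{Q} and Lemmas \ref{alg} and \ref{tang},
$\|\tilde R\|_*=\cO_1$. Let $F$ solve the equation of Lemma \ref{homo}(iii) for
$\tilde R$, so that $\|F\|_1=\cO_1$. We set
\[
\Phi_+:=\Phi(\mathrm{Id}+F),\qquad N_+:=N^\circ+[\tilde R].
\]
Expanding the product $(D_++N^\circ+\tilde R)(\mathrm{Id}+F)$ we find
\[
R_+=(\mathrm{Id}+F)^{-1}\Big(\hat\varpi\cdot\partial_\theta F
+(\mathrm{Id}-\Pi_K)\tilde R+\tilde RF-F[\tilde R]\Big).
\]
Hence $\|R_+\|_*=\cO_2$ by Lemma \ref{alg}.

\subsection{KAM iteration}

We have shown that, for an absolute constant $C$,
\[
\mathrm{err}(\Sigma_+)\le\gamma^{2M-C},\qquad
\mathrm{dist}(\Sigma_+,\Sigma)\le\gamma^{M-C}.
\]
For $M\ge3C$ these are at most $\gamma_{n+1}^M$ and $\gamma_n^{2M/3}$. Since
$\sum_n\gamma_n^{2M/3}\le\gamma_0^{M/2}$, the induction closes and proves (i).

The operations in the step are holomorphic, do not involve $\gamma_0$, and give
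$\Sigma_+=\Sigma$ when $\sg=0$ and $\Sigma=\Sigma_0$. Under the scaling in (ii), the
quantities $E_1$, $\partial_{\omega_k}\cF$, $\zeta$ and $h$ are multiplied by $t$,
while $\cL$ and $\hat\omega$ are unchanged. For real data the operations commute
with complex conjugation, which sends $z_j^\pm$ to $\overline{z_j^\mp}$. Thus the
entries $\pm\ii\Omega_j$ of $N$ are conjugate to each other, and $\Omega_j$ is real.
This proves (ii).

If the algorithm never stops, all components converge by (i). The limit has zero
errors, and $T_2=0$ by Lemma \ref{tang}. For $0<|\ell|\le K_n$ we have
$|\varpi\cdot\ell|\ge\gamma_n-CK_n\gamma_n^{2M/3}>0$, so $\omega=c\varpi$ is
rationally independent.

\smallskip\noindent{\bf Proof of (S2).} Fix $\varphi\in\T^\nu$, and let $h(t,x)$ be
even in $x$. The diffeomorphism of the cylinder
\[
\tau=ct-\chi\ev(\varphi+\omega t,x),\qquad \sigma=x+\chi\od(\varphi+\omega t,x)
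\]
satisfies $G(\varphi+\omega t,x)=(\varphi+\varpi\tau,\sigma)$. Write
$h(t,x)=H(\tau,\sigma)$. The identities of section \ref{sec:lin} involve $\theta$
only through $D$. So they hold for functions of $(\tau,\sigma)$, with
$D=\partial_\tau$ and coefficients evaluated at $\theta=\varphi+\varpi\tau$. As the
errors vanish, $h$ solves the equation linearized at $u(\varphi+\omega t,x)$ if and
only if $\zeta:=\Phi^{-1}\mathcal KH$ solves $\partial_\tau\zeta+N\zeta=0$.

Define $\mathcal R(\varphi)(h,h_t)|_{t=0}:=\zeta|_{\tau=0}$. This map is a
composition of three maps.
\begin{itemize}
\item The first sends the Cauchy data on $\{t=0\}$ to those on $\{\tau=0\}$. The
equation is strictly hyperbolic with smooth coefficients, and both curves are
smooth and spacelike, uniformly in $\varphi$. By the standard energy estimates, this
is an isomorphism of $H^{s+1}\times H^s$ with uniform bounds, strongly continuous in
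$\varphi$. It preserves evenness.
\item The second is $(H,H_\tau)\mapsto\mathcal KH$, an isomorphism from the even
functions in $H^{s+1}\times H^s$ onto $H^s\times\R$.
\item The third is $\Phi^{-1}(\varphi)$. The matrices $\Phi^{\pm1}$ are bounded on
$\ell^2_s$ because they decay exponentially off the diagonal.
\end{itemize}
Translating $t$ by $t_0$ replaces $\varphi$ by $\varphi+\omega t_0$ and translates
$\tau$ by $ct_0$. Hence
\[
\mathcal R(\varphi+\omega t)(h,h_t)(t)=e^{-ctN}\,\mathcal R(\varphi)(h,h_t)(0).
\]
For real $h$ we have $\zeta_j^+=\overline{\zeta_j^-}$. Taking $\zeta_j:=\zeta_j^-$,
we obtain (S2) with $T=-cT_1$ and $\mu_j=c\,\Omega_j$. The proof of Theorem
\ref{KAM} is complete.

\smallskip\noindent{\bf Proof of Theorem \ref{meas}.} Let $\mathcal U_{n+1}$ be the
complex $\gamma_n^2$-neighbourhood of $\cP_{n+1}$. We claim that $\Sigma_n$ is defined
on $\mathcal U_n$ for every $n$. Assume this up to the index $n$. For $k<n$, the
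increments from $k$ to $k+1$ of the functions listed in (i) are holomorphic and
$O(\gamma_k^{2M/3})$ on $\mathcal U_{k+1}$. By Cauchy estimates, $\varpi_n$ and the
$\Omega_{n,j}$ have uniformly bounded derivatives on $\mathcal U_{n+1}$. On a ball of
radius $\gamma_n^2$ centred in $\cP_{n+1}$, a divisor of order at most $K_n$
therefore varies by at most $CK_n\gamma_n^2\le\gamma_n$. This proves the claim. The
sets $\cP_n$ are closed by continuity.

Now multiply the increment from $n$ to $n+1$ by a smooth cut-off which equals $1$ on
$\cP_{n+1}$, is supported in its real $\gamma_n^2/2$-neighbourhood, and has $k$-th
derivatives $O(\gamma_n^{-2k})$. The product has $C^{k_0}$ norm
$O(\gamma_n^{2M/3-2k_0})\le\gamma_n$. This proves (i).

For (ii), the divisors with $\ell=0$ are bounded away from zero. Since
$\Omega_j=j+O(\jb j^{-1})$, a divisor with $0<|\ell|\le K_n$ can be small only if
$|k|$, $j$ or $|i\pm j|$, according to its type, is at most $CK_n$. Let
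$j_*:=\gamma_n^{-\alpha/2}$. Leaving aside the differences with
$\min\{i,j\}\ge j_*$, there are at most $CK_n^{\nu+2}j_*$ such divisors. Each of them
excludes a set of measure at most $B(2\gamma_n)^\alpha$. If $\min\{i,j\}\ge j_*$, then
$|\varpi\cdot\ell+\Omega_i-\Omega_j|<2\gamma_n$ implies
$|\varpi\cdot\ell+i-j|\le C/j_*$. These cases together exclude at most
$CK_n^{\nu+1}Bj_*^{-\alpha}$. Adding the two contributions gives (ii). \qed

\section{Proof of Theorems \ref{main}, \ref{twist} and \ref{allm}}

Choose $a$ so that $g$ is holomorphic and bounded for $|\mathrm{Im}\,x|<3a$,
$|J|<a$. We look for solutions $y=\e u(\omega t,x)$, and so we take
\[
\sg(x,J):=\e^{-1}g(x,\e J),\qquad \gamma_0:=\e^{1/(3M)} .
\]
On the domain in (A) we have $|\sg|\le C\e\gamma_0^{-4}\le\gamma_0^{2M}$. Thus
Theorems \ref{KAM} and \ref{meas} apply for small $\e$. We let $\e$ run over the
negative powers of $2$, and set
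$\mathcal B_\e(m):=\{\xi\in\cQ:(m,\xi)\notin\cP_\infty\}$.

\begin{lemma}\label{red}
If $|\mathcal B_\e(m)|\to0$ as $\e\to0$ for each $\xi_*=1/2,1/3,\dots$, then $m$ is
regular.
\end{lemma}

\begin{proof}
By Theorem \ref{meas}(i), the amplitude $\xi\mapsto\fa(u)$ of the limit solution
extends to a map on $\cQ$ which is $O(\gamma_0)$-close to the identity in $C^1$. So
the image $\mathcal C_{\e,\xi_*}$ of $\cQ\setminus\mathcal B_\e(m)$ is a compact set
which covers $\cQ$ up to a set of measure $o(1)$. Let $\mathcal C$ be the union of
the sets $\e\,\mathcal C_{\e,\xi_*}$ over all $\xi_*$ and all $\e$ so small that the
theorems apply and $\gamma_0\le\xi_*^2$. If $\e/2<\rho\le\e$, then
$|(0,\rho)^\nu\setminus\mathcal C|\le\e^\nu(\nu\xi_*+o(1))$ for each $\xi_*$. Hence
$\mathcal C$ has density one.

The solution with amplitude $\xi'\in\e\,\mathcal C_{\e,\xi_*}$ differs from $u_{\xi'}$
by $O(\e\gamma_0)$ on a fixed strip, and $\omega-\bar\omega=O(\gamma_0)$. Since
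$|\xi'|\ge\e\gamma_0^{1/2}/2$, (S1) follows. Theorem \ref{KAM}(iii) gives (S2).
\end{proof}

We also need a standard estimate of sublevel sets, see for instance \cite{Ru}.

\begin{lemma}\label{sub}
Let $\phi$ be a real function on a fixed box, with derivatives of orders
$1,\dots,k_0$ bounded by a constant. Suppose that at each point some partial
derivative of order between $1$ and $k_0-1$ has modulus at least $\beta\in(0,1]$.
Then $|\{|\phi|\le t\}|\le C\beta^{-2}t^{1/k_0}$ for $t\le1$. In dimension one, this
set is covered by $C\beta^{-1}$ intervals of length $C\beta^{-1}t^{1/k_0}$.
\end{lemma}

\begin{proof}
Cut the box into boxes of side $\beta/C$. On each of them, by polarization, some
directional derivative of order $k<k_0$ has modulus at least $\beta/C$. On a segment
in that direction, the sublevel set has at most $k+1$ components by Rolle's theorem.
Taking a $k$-th finite difference shows that each has length at most
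$C(t/\beta)^{1/k}$.
\end{proof}

\subsection{Transversality and conclusion of the proof of Theorem \ref{main}}

\begin{lemma}\label{vdm}
There is $\beta>0$ such that every function $\phi(m)$ in \eqref{div0} satisfies, on
$[m_1,m_2]$,
\[
\max_{1\le k\le\nu+2}|\partial_m^k\phi|\ge\beta|\ell|,\qquad
\max_{1\le k\le\nu+3}|\partial_m^k\phi|\le\beta^{-1}|\ell| .
\]
\end{lemma}

\begin{proof}
For $k\ge1$ we have $\partial_m^k\lambda_j=b_k\lambda_jx_j^k$, where
$x_j:=\lambda_j^{-2}$ and $b_k\ne0$ is a numerical constant. This gives the upper
bound. Choose $h\in\cI$ with $|\ell_h|\ge|\ell|/\nu$. Let $i,j\notin\cI$ be the
indices occurring in $\phi$, chosen arbitrarily if absent. The polynomial
\[
P(x):=x(x-x_i)(x-x_j)\prod_{h'\in\cI\setminus\{h\}}(x-x_{h'})
=\sum_{k=1}^{\nu+2}P_kx^k
\]
has bounded coefficients, and $|P(x_h)|$ is bounded below, uniformly in $i,j,m$. The
lower bound follows from
$\sum_kP_kb_k^{-1}\partial_m^k\phi=\ell_h\lambda_hP(x_h)$.
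\end{proof}

Take $k_0:=\nu+3$ and fix an admissible $M$. Fix $[m_1,m_2]$ and $\xi_*$, and
consider the Borel set
\[
\mathcal N:=\{m\in[m_1,m_2]:\ |\mathcal B_\e(m)|\not\to0\}.
\]
By Lemma \ref{red}, the non-regular masses are contained in a countable union of such
sets. So it suffices to show that $\mathcal N$ has Hausdorff dimension zero.

Suppose not. By Frostman's lemma \cite[Theorem 8.8]{Ma}, $\mathcal N$ carries a
probability measure $\mu_0$ such that $\mu_0(\Delta)\le C|\Delta|^\kappa$ for all
intervals $\Delta$ and some $\kappa\in(0,1]$. By Theorem \ref{meas}(i), an extended
divisor $\phi$ with $\ell\ne0$ differs from the corresponding function \eqref{div0}
by $O(\gamma_0|\ell|)$ in $C^{k_0}$. So it satisfies the bounds of Lemma \ref{vdm}
with $\beta/2$. Applying Lemma \ref{sub} to $\phi/|\ell|$ for each fixed $\xi$, we see
that $\mu:=\mu_0\otimes d\xi$ satisfies the hypothesis of Theorem \ref{meas}(ii), with
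$\alpha=\kappa/k_0$ and $B$ independent of $n$ and $\e$. Hence
\[
\int|\mathcal B_\e(m)|\,d\mu_0(m)\le C\sum_{n\ge0}K_n^{\nu+2}\gamma_n^{\alpha^2/2}
\le C\gamma_0^{\alpha^2/3}.
\]
The right hand side is a positive power of $\e$, so it is summable over dyadic $\e$.
Thus $|\mathcal B_\e(m)|\to0$ for $\mu_0$-almost every $m$, which contradicts
$\mu_0(\mathcal N)=1$. Theorem \ref{main} is proved.

\subsection{Lindstedt series and proof of Theorem \ref{twist}}\label{sec:twist}

The functions \eqref{div0} are algebraic over $\mathbb Q(m)$, and they are not constant
by Lemma \ref{vdm}. So every resonant mass is an algebraic number.

Let $m$ be non-resonant. We solve $\cF(u,\omega)=0$ and $Y\chi+b=c$ by formal series
in $\e$, starting from $(u,\omega,\chi,c)=(u_\xi,\bar\omega,0,1)$, with $u$ bi-even,
$\fa(u)=\xi$ and $\chi$ jointly odd. At order $\e^k$ the equations are
\begin{align*}
(\partial_{\bar\omega}^2-\partial_x^2+m)u^{(k)}
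-2\sum_{h\in\cI}\lambda_h\omega_h^{(k)}\xi_h\cos\varphi_h\cos hx&=\text{known terms},\\
(\partial_{\bar\omega}+\partial_x)\chi^{(k)}-c^{(k)}&=\text{known terms}.
\end{align*}
By non-resonance, the kernel of the first operator on bi-even functions is spanned by
the $\cos\varphi_h\cos hx$, $h\in\cI$, and the kernel of the second consists of the
constants. So the equations have a unique solution. By induction, $u^{(k)}$ and
$\chi^{(k)}$ are homogeneous polynomials of degrees $k+1$ and $k$ in the variables
$\xi_he^{\pm\ii\varphi_h}$, with coefficients analytic in $x$. Therefore
\[
\omega/c=\bar\omega+\sum_{k\ge1}\e^k\varpi^{(k)}(\xi),
\]
where $\varpi^{(k)}$ is a homogeneous polynomial of degree $k$. Setting $\e=1$ gives
the series in the definition of a twisting mass. The equations at order two, with
$b=1+\frac12(\partial_{y_{xx}}+\partial_{y_{tt}}-\partial_{y_{xt}})\sg+\dots$, give
\eqref{twistf}.

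At each order only finitely many $\ell$ occur. For each of them, only finitely many
denominators vanish near a given mass, and none vanishes identically. Hence the
coefficients of the $\varpi^{(k)}$ are meromorphic in $m$ near $(0,\infty)$. If one
non-resonant mass is twisting, some $\nu\times\nu$ minor of these coefficients is not
identically zero, and so it has countably many zeros. The second assertion of Theorem
\ref{twist} thus follows from the first.

Now let $m$ be non-resonant and twisting. Choose $d$ so that the components of
$\sum_{k=1}^d\varpi^{(k)}$ are linearly independent. Put $k_0:=2d+1$ and
$\alpha:=1/k_0$, and fix an admissible $M$. Choose $n_*$, independent of $\e$, such
that $\gamma_{n_*}^{\alpha^2/3}\le\e^{2d+1}$.

\smallskip\noindent{\bf Divisors of low order.} For each $K$, the numbers \eqref{div0}
with $0<|\ell|\le K$ are bounded away from zero uniformly in $i,j,k$. Indeed
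$\lambda_i-\lambda_j$ is close to an integer when $i,j$ are large, and only finitely
many of the other numbers can be small. So, for small $\gamma_0$, the first $n_*$ steps
can be performed for all $\xi$ in a complex neighbourhood of $\cQ$, and they exclude no
point of $\cQ$.

\smallskip\noindent{\bf Expansion of the frequencies.} We apply this last remark also
with one fixed $\gamma_0$, and with $\e$ in a small complex disc. By Theorem
\ref{KAM}(ii) we obtain the same $\Sigma_{n_*}$. It is holomorphic in $(\e,\xi)$ and
equals $\Sigma_0$ at $\e=0$, and the $\Omega_{n_*,j}-\lambda_j$ are bounded uniformly in
$j$. We take $\xi':=\fa(u_{n_*})=\xi+O(\e)$ as a new parameter.

By Theorem \ref{KAM}(i) with $\gamma_0=\e^{1/(3M)}$, the errors $E_1,E_2$ of
$\Sigma_{n_*}$ are $O(\e^{d+1})$. By uniqueness, the Taylor expansion in $\e$ of
$(u,\omega,\chi,c)_{n_*}$ agrees with the Lindstedt series up to order $d$. Moreover, by
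the scaling property in Theorem \ref{KAM}(ii), the frequencies are invariant under
$(\e,\xi')\mapsto(\e/t,t\xi')$ for $t$ near $1$. Hence each divisor of $\Sigma_{n_*}$
with $\ell\ne0$ has the form
\[
\phi=\phi_0+\sum_{k=1}^d\e^k\phi_k(\xi')+O(\e^{d+1}|\ell|),\qquad
\phi_k=\ell\cdot\varpi^{(k)}+O(1),
\]
where $\phi_0$ is constant and $\phi_k$ is homogeneous of degree $k$. The remainders are
uniform in $i,j,\ell$ on a complex neighbourhood of $\cQ$, and so are their derivatives
on a smaller one.

\smallskip\noindent{\bf Divisors of high order.} By the choice of $d$, there is $K_*$
with the following property. For $|\ell|>K_*$ there are $1\le k\le d$ and a partial
derivative $\partial$ of order $k$ such that $|\partial\phi_k|\ge|\ell|/C$ everywhere.
By Euler's identity, the operator
\[
\partial\circ\prod_{0\le k'\le d,\ k'\ne k}(\xi'\cdot\partial_{\xi'}-k')
\]
annihilates the terms $\phi_{k'}$, $k'\ne k$. It has order at most $2d$ and no term of
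order zero. So at each point some partial derivative of $\phi$ of order between $1$ and
$2d$ has modulus at least $\e^d|\ell|/C$.

This property survives the return to the variable $\xi$. It also holds for the extended
divisors of $\Sigma_n$, $n\ge n_*$, because these differ from $\phi$ by
$O(\gamma_{n_*}|\ell|)=O(\e^{d+1}|\ell|)$ in $C^{k_0}(\cQ)$. Lemma \ref{sub} gives
\[
|\{\xi\in\cQ:|\phi|\le t\}|\le C\e^{-2d}t^\alpha .
\]
The same bound holds for $0<|\ell|\le K_*$, since those divisors are bounded away from
zero. Theorem \ref{meas}(ii), applied to the Lebesgue measure on $\{m\}\times\cQ$, yields
\[
|\mathcal B_\e(m)|\le C\e^{-2d}\sum_{n\ge n_*}K_n^{\nu+2}\gamma_n^{\alpha^2/2}\le C\e .
\]
By Lemma \ref{red}, $m$ is regular.

\subsection{Proof of Theorem \ref{allm}}

We use the following result, which is \cite[Theorem 4.1]{BBP} applied as in
\cite[section 7]{BBP}. It requires the twist condition, but not the condition on the
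mass. Here $\xi$ denotes the actions of \cite{BBP}, and $\mathsf n:=4\nu-1$.

Let $\tau>2\nu+3$ be large, $\rho$ small and $\gamma=\mathrm{const}\cdot\rho^{8/5}$. On the
cube $[2\rho/3,3\rho/4]^\nu$ there are frequencies
\[
\omega^\infty=\bar\omega+A\xi+\mathsf r,\qquad
\Omega^\infty_j=\lambda_j+\lambda_j^{-1}\vec a\cdot\xi+\mathsf r_j,
\]
where $A$ is invertible and $\vec a=4A^T\bar\omega/\mathsf n$. The functions
$\mathsf r,\mathsf r_j$ are $O(\gamma)$ and have Lipschitz constants $o(1)$, uniformly in
$j$. Moreover $|\mathsf r_i-\mathsf r_j|\le C\gamma^{2/3}/\min\{i,j\}$ for
$i,j\ge C\gamma^{-1/3}$. The solution of \cite[Theorem 1.1]{BBP} exists at every $\xi$ such
that, for all $\ell\ne0$, $k\in\Z$ and $i,j\notin\cI$,
\begin{gather}
|\omega^\infty\cdot\ell+\Omega_j^\infty|,\
|\omega^\infty\cdot\ell+\Omega_i^\infty\pm\Omega_j^\infty|\ge2\gamma|\ell|^{-\tau},
\label{mel}\\
|\omega^\infty\cdot\ell+k|\ge2\gamma^{2/3}|\ell|^{-\tau},\qquad
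|(\bar\omega+A\xi)\cdot\ell|\ge2\gamma^{2/3}|\ell|^{-\nu}.\label{mel0}
\end{gather}
(The conditions with $\ell=0$ hold automatically.) The condition on the mass serves in
\cite{BBP} to show that the excluded set has measure $O(\rho^{\nu-1}\gamma^{2/3})$, which is
$o(\rho^\nu)$. We prove this estimate for every $m$.

Let $(\Lambda,\Lambda')$ be $(\lambda_j,\lambda_j^{-1})$ or
$(\lambda_i\pm\lambda_j,\lambda_i^{-1}\pm\lambda_j^{-1})$, with $i,j\notin\cI$. The affine part
of a divisor in \eqref{mel} has constant term $\bar\omega\cdot\ell+\Lambda$ and gradient
$A^T(\ell+4\Lambda'\bar\omega/\mathsf n)$.

\begin{lemma}\label{arith}
For $\ell\in\Z^\nu\setminus\{0\}$, the constant term and the gradient do not both vanish.
\end{lemma}

\begin{proof}
Suppose they do. Then the positive integer $P:=\mathsf n\,\ell\cdot\ell$ equals
$4\Lambda\Lambda'$. If $\Lambda=\lambda_j$ this gives $P=4$, which is not a multiple of
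$\mathsf n$. If $\Lambda=\lambda_i-\lambda_j$ it gives $P\le0$. So let
$\Lambda=\lambda_i+\lambda_j$. The numbers $s_1:=4\Lambda'\lambda_i$ and
$s_2:=4\Lambda'\lambda_j$ exceed $4$, and satisfy $(s_1-4)(s_2-4)=16$ and $s_1+s_2=P$. Thus they
are the roots of $s^2-Ps+4P$, and $P\ge16$.

If the roots are rational they are integers, and $P\in\{16,18,25\}$. Since
$\mathsf n\equiv3\pmod4$ divides $P$, we get $\mathsf n=3$, $\nu=1$ and $\ell^2=6$, which is absurd.

Otherwise $s_1,s_2$ are conjugate quadratic irrationals. For each $k\in\cI$ we have
$\mathsf n|\ell_k|=4\Lambda'\lambda_k$, so that
\[
\frac{s_1^2-\mathsf n^2\ell_k^2}{s_2^2-\mathsf n^2\ell_k^2}=\frac{i^2-k^2}{j^2-k^2}\in\mathbb Q .
\]
Conjugation inverts the left hand side, so it equals $\pm1$. It equals $-1$ because
$s_1\ne s_2$. Hence $P(P-8)=2\mathsf n^2\ell_k^2$ for every $k\in\cI$. The $|\ell_k|$ are distinct,
so $\nu=1$. Then $\mathsf n^2\ell_k^2=3P$ and $P=14$, a contradiction.
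\end{proof}

It follows that, for small $\rho$, each divisor in \eqref{mel} either has modulus at least $1/C$
on the cube, or has an affine part with gradient at least $1/C$. For large $|\ell|$ this is clear,
because $\Lambda'$ is bounded. For bounded $\ell$, the gradient is close to $A^T\ell$ if all normal
indices are large, and the divisor is large if one index is bounded and the other is large. Finitely
many cases remain, and Lemma \ref{arith} covers them. Consequently each condition in \eqref{mel}
excludes a set of measure $O(\rho^{\nu-1}\gamma|\ell|^{-\tau})$.

Fix $\ell\ne0$ and let $j_*:=C\gamma^{-1/3}|\ell|^{\tau/2}$. Leaving aside the differences with
$\min\{i,j\}\ge j_*$, only $O(|\ell|j_*)$ divisors in \eqref{mel} can be small. A small difference
with $\min\{i,j\}\ge j_*$ lies within
\[
C\big(|\ell|j_*^{-2}+\gamma^{2/3}j_*^{-1}\big)\le C\gamma^{2/3}|\ell|^{-\tau/2}
\]
of one of $O(|\ell|)$ functions $\omega^\infty\cdot\ell+k$. These functions, like those in
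\eqref{mel0}, grow at a rate at least $|\ell|/C$ in the direction of $A^T\ell$. The total excluded
measure is therefore at most
\[
C\rho^{\nu-1}\gamma^{2/3}\sum_{\ell\ne0}\big(|\ell|^{1-\tau/2}+|\ell|^{-\nu-1}\big)
\le C\rho^{\nu-1}\gamma^{2/3}.
\]
This proves Theorem \ref{allm}.

\end{document}
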